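\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[left=1in,right=1in,top=1.2in,bottom=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Regularisation by common transport noise]{Regularisation by Common Transport Noise of Singular Interacting Particle Systems and their Mean Field Limits}
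\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study singular particle systems carried by a common, rough, incompressible random velocity field, with no idiosyncratic noise and no modification of the kernel. For planar point vortices and Coulomb gases we show that a logarithmically rough field gives pathwise uniqueness and the mean field limit for every non-negative vorticity of finite energy, that is in Delort's class. For vortex sheets we obtain the same conclusions with a Kraichnan field of H\"older exponent $\alpha<1/4$. For general kernels of order $|z|^\beta$ with $\beta>2\alpha-1$, in any dimension $d\geq2$, we prove a Dobrushin type estimate and an algebraic rate of convergence from arbitrary initial configurations. We show that this last threshold is sharp.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Particles which interact through a kernel $K:\bR^d\setminus\{0\}\to\bR^d$ and are all carried by the same random velocity field $W$ obey the equations
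\begin{equation}\label{eq:IPS}
\dd X^i_t=\frac1N\sum_{j\neq i}K(X^i_t-X^j_t)\dd t+W(\dd t,X^i_t),\qquad i=1,\ldots,N.
\end{equation}
Point vortices in a turbulent fluid are the standard example. As $N\to\infty$ one expects the empirical measure $\mu^N_t:=\frac1N\sum_i\delta_{X^i_t}$ to approach a solution of the stochastic McKean--Vlasov equation
\begin{equation}\label{eq:MKV}
\dd\mu_t+\nabla\cdot\big(\mu_t\,K*\mu_t\big)\dd t+\nabla\cdot\big(\mu_t\,W(\dd t)\big)=\tfrac12\Delta\mu_t\dd t .
\end{equation}
The Laplacian is only an It\^o correction, so that \eqref{eq:MKV} is formally a pure transport equation. For the Biot--Savart kernel it is the two dimensional Euler equation with transport noise.

If $K$ and $W$ are Lipschitz then the limit holds as soon as the initial empirical measures converge \cite{Dob,CF}. For singular kernels the known results, without noise or with a smooth common noise, ask for a regular limit, typically one with a bounded density or a Lipschitz velocity \cite{Ser,Ros,NRS,NS}. Some such assumption cannot be avoided, see Section~\ref{sec:Applications}. For non-negative vortex sheets, weak solutions of the Euler equation exist \cite{Del,Maj}, but their uniqueness is unknown and the point vortex method is only known to converge along subsequences \cite{Sch,LX}. With forcing, uniqueness already fails for vorticities in $L^p$ \cite{Vis}.

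It is then natural to ask whether a \emph{common} noise can restore the mean field limit for irregular kernels and irregular data. Harang and Mayorcas \cite{HM} showed that it can, for every kernel in a Besov space, if an irregular path is inserted in the argument of $K$. As they explain, an additive common noise which acts only on the particles cancels from the interaction and has no such effect. Subsequent work has mostly returned to independent noises, see \cite{GLM} for fractional Brownian motions. Smooth transport noise prevents the collapse of finitely many vortices \cite{FGP}, and some special classes of McKean--Vlasov equations are regularised by common noise \cite{Marx,CJ}, but these results do not give a mean field limit for singular pairwise interactions.

In this article we answer the question for \eqref{eq:IPS}, leaving the kernel untouched and taking $W$ to be a spatially rough field of Kraichnan type \cite{Kra,LJR}. Our starting point is the discovery of Coghi and Maurelli \cite{CM} that such a field dissipates negative Sobolev norms. They used it to prove weak existence for the Euler equation with vorticity in $H^{-1}$, and pathwise uniqueness for vorticity in $L^p$, $p>3/2$. The mechanism was analysed further in \cite{GGM}, and uniqueness was extended to other exponents and active scalars, still with $L^p$ data, in \cite{BGM,JL}. To the best of our knowledge, neither uniqueness for measure valued vorticity nor a mean field limit has been obtained in this setting.

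Methodologically we add three ingredients. Firstly, we choose a covariance for which the dissipation is an exact mixture of Gaussian kernels, so that it survives the removal of the diagonal needed for point particles. Secondly, we compare solutions in a distance which is finite for atoms but whose dissipation controls the difference of the forces uniformly in space. Thirdly, for logarithmic interactions, we combine the decay of circulation observed by Majda \cite{Maj} with the time integrability of the dissipation. In Section~\ref{sec:Sheets} we also use the modulated energy method of \cite{Due,Ser}.

\subsection{Main results}
We first describe the noise and the notion of solution. We fix $T>0$, $d\geq2$, $\alpha\in(0,1/2)$ and a probability measure $\Pi$ on $(0,\alpha]$, and we set
\begin{equation}\label{eq:b}
\gamma:=2-2\alpha\in(1,2),\qquad b(r):=\int\Big(\frac{r^2}{1+r^2}\Big)^{\alpha'}\Pi(\dd\alpha').
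\end{equation}
We let $W_t(x)=\sum_k\sigma_k(x)W^k_t$ be the isotropic, divergence free Gaussian field, white in time, whose covariance $C(x-y)=\sum_k\sigma_k(x)\otimes\sigma_k(y)$ satisfies $C(0)=I$ and $z\cdot C(z)z=(1-b(|z|))|z|^2$. It is constructed in Section~\ref{sec:Noise}. Two cases are of particular interest.
\begin{itemize}
\item If $\Pi=\delta_\alpha$ then $b(r)\sim r^{2\alpha}$ as $r\to0$. This is a \emph{Kraichnan field} of H\"older exponent $\alpha$.
\item If $\Pi(\dd\alpha')$ is proportional to $(\alpha')^{a-1}\dd\alpha'$ then $b(r)\asymp(\log\frac1r)^{-a}$. This \emph{logarithmic field} is function valued and has a continuous covariance, but no H\"older regularity.
\end{itemize}
We adopt the convention $K(0)=0$.

\begin{definition}\label{def:Solution}
Let a stochastic basis carry the independent Brownian motions $W^k$. A \emph{solution} of \eqref{eq:MKV} is an adapted, weakly continuous, $\cP(\bR^d)$ valued process with deterministic $\mu_0$, such that almost surely $\int_0^T\iint|K(x-y)|\mu_t(\dd x)\mu_t(\dd y)\dd t<\infty$ and, for all $\varphi\in C^2_b$,
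\begin{equation}\label{eq:Weak}
\dd\langle\mu_t,\varphi\rangle=\big\langle\mu_t,\tfrac12\Delta\varphi+(K*\mu_t)\cdot\nabla\varphi\big\rangle\dd t+\sum_k\langle\mu_t,\sigma_k\cdot\nabla\varphi\rangle\dd W^k_t .
\end{equation}
It is \emph{determined by the noise} if it is a non-anticipative measurable function of $W$. A \emph{particle system} is any probabilistically weak solution of \eqref{eq:IPS} on $[0,T]$ which starts from distinct deterministic points and has no collisions.
\end{definition}

The empirical measure of a particle system is itself a solution, so the uniqueness classes below exclude atoms. A solution determined by the noise can be realised on the basis of any particle system, and this is how we compare the two. We write $\dist$ for the metric of weak convergence given in \eqref{eq:dist}.

Our first two results concern the planar kernels
\begin{equation}\label{eq:Log}
K(z)=M\frac{z}{|z|^2},\qquad M\in\bR^{2\times2},\quad M+M^{\mathsf T}\geq0 .
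\end{equation}
These include point vortices, for which $M$ is antisymmetric, and the repulsive Coulomb gas. With $h_0(z):=b'(|z|)/|z|$ and $h_0(0):=\infty$ we set
\[
\cV(\mu):=\int|x|^2\mu(\dd x)+\iint\log_+\frac1{|x-y|}\,\mu(\dd x)\mu(\dd y),\qquad \cD(\mu):=\iint h_0(x-y)\mu(\dd x)\mu(\dd y).
\]
For empirical measures the diagonal is removed from both integrals. We say that a solution has \emph{finite energy} if $\sup_{t\leq T}\cV(\mu_t)+\int_0^T\cD(\mu_t)\dd t<\infty$ almost surely. The proofs of all four statements below are completed in Section~\ref{sec:Proofs}.

\begin{theorem}[Data of finite energy]\label{th:Delort}
Let $d=2$, let $K$ be given by \eqref{eq:Log}, and assume that for some $a\in(0,1/2)$ we have $b(r)\gtrsim(\log\frac1r)^{-a}$ near zero. Then for every $\mu_0\in\cP(\bR^2)$ with $\cV(\mu_0)<\infty$ there is a pathwise unique solution $\mu$ of finite energy, and it is determined by the noise. Particle systems exist from all distinct initial points. If $\mu^N_0\to\mu_0$ weakly and $\sup_N\cV(\mu^N_0)<\infty$, then
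\begin{equation}\label{eq:Convergence}
\sup_{t\leq T}\dist(\mu^N_t,\mu_t)\to0\quad\text{in probability.}
\end{equation}
\end{theorem}

If the initial vorticity has positive dimension then a H\"older continuous field is enough.

\begin{theorem}[Vortex sheets]\label{th:Sheets}
Let $d=2$, let $K$ be given by \eqref{eq:Log} with $M$ antisymmetric, and let $\Pi=\delta_\alpha$ with $\alpha<1/4$. Let $\mu_0\in\cP(\bR^2)$ have a finite second moment and satisfy
\begin{equation}\label{eq:Frostman}
\iint|x-y|^{-\vartheta}\mu_0(\dd x)\mu_0(\dd y)<\infty\quad\text{for some }\vartheta>4\alpha .
\end{equation}
Then there is a pathwise unique solution $\mu$ of finite energy such that, for some $q>\gamma/(\gamma-1)$, almost surely $\int_0^T\|\mu_t\|_{L^2}^q\dd t<\infty$. It is determined by the noise. Furthermore, \eqref{eq:Convergence} holds whenever $\mu_0^N\to\mu_0$ weakly, with bounded second moments, and
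\[
\frac1{N^2}\sum_{i\neq j}\log|X^i_0-X^j_0|\to\iint\log|x-y|\,\mu_0(\dd x)\mu_0(\dd y).
\]
\end{theorem}

For slightly less singular kernels we need no structure on $K$ and no regularity of the data. We assume that, for some $\beta\in(2\alpha-1,0)$, the kernel is $C^{d+1}$ away from the origin and
\begin{equation}\label{eq:K}
|\nabla^nK(z)|\lesssim|z|^{\beta-n},\qquad n=0,\ldots,d+1 .
\end{equation}
For $\theta\in(0,1)$ we use the energy distance \cite{SR},
\[
\rho_\theta(\mu,\nu)^2:=-\iint|x-y|^\theta(\mu-\nu)(\dd x)(\mu-\nu)(\dd y)=c_{d,\theta}\int\frac{|\hat\mu-\hat\nu|^2}{|\xi|^{d+\theta}}\dd\xi .
\]
Convergence in $\rho_\theta$ implies weak convergence, and is implied by convergence in the $1$-Wasserstein distance.

\begin{theorem}[Arbitrary data]\label{th:General}
Let $K$ satisfy \eqref{eq:K}. Then particle systems exist from all distinct initial points. For every $\mu_0\in\cP_1(\bR^d)$ there is a pathwise unique solution such that
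\begin{equation}\label{eq:Class}
\EE\int_0^T\iint|x-y|^{\beta-1}\mu_t(\dd x)\mu_t(\dd y)\dd t<\infty,
\end{equation}
and it is determined by the noise. Let $2\alpha<\theta<1\wedge(\gamma+2\beta)$ and $\kappa<\theta/4$. Then there is a constant $C$, independent of $N$ and of the initial data, such that for any two such solutions $\mu,\nu$ and any particle system,
\begin{equation}\label{eq:Dobrushin}
\EE\sup_{t\leq T}\rho_\theta(\mu_t,\nu_t)\leq C\rho_\theta(\mu_0,\nu_0),\qquad
\EE\sup_{t\leq T}\rho_\theta(\mu^N_t,\mu_t)\leq C\big(\rho_\theta(\mu^N_0,\mu_0)+N^{-\kappa}\big).
\end{equation}
\end{theorem}

The interval for $\theta$ is non-empty precisely because $\beta>2\alpha-1$, and this exponent cannot be lowered.

\begin{proposition}[Sharpness]\label{prop:Sharp}
Let $\Pi=\delta_\alpha$ and $K(z)=-|z|^{\beta-1}z$ with $-1<\beta<2\alpha-1$. Then every solution with $\mu_0=\delta_0$ remains a Dirac mass, and none of them is determined by the noise.
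\end{proposition}

\begin{remark}
The hypotheses are unchanged when $K$ is multiplied by a positive constant. By a change of time, all results therefore hold for a noise of arbitrarily small intensity. The assumptions on $\mu_0^N$ in Theorems~\ref{th:Delort} and \ref{th:Sheets} hold almost surely for independent samples of $\mu_0$.
\end{remark}

\begin{remark}
In a rough field a single particle is not a function of $W$ \cite{LJR}. The theorems show that this additional randomness disappears in the mean field limit. We do not treat circulations of both signs, atomic data for the kernels \eqref{eq:Log}, or the endpoints $\beta=2\alpha-1$ and $a=1/2$. We also use the explicit form \eqref{eq:b} of the covariance.
\end{remark}

\subsection{Structure and Outline}
Section~\ref{sec:Noise} constructs the noise and describes the dissipation that it produces. In Section~\ref{sec:General} we prove the stability estimate for the kernels \eqref{eq:K}. Section~\ref{sec:Log} contains the uniqueness results for logarithmic interactions, and Section~\ref{sec:Sheets} the comparison of point vortices with vortex sheets. In Section~\ref{sec:Proofs} we combine these estimates with a compactness argument to prove the main results. We close with some examples in Section~\ref{sec:Applications}.

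\subsection{Notations}
We write $\cP(\bR^d)$ for the probability measures and $\cP_1(\bR^d)$ for those with a finite first moment. We abbreviate $\iint\Phi(x-y)\mu(\dd x)\nu(\dd y)$ to $\iint\Phi\,\mu\nu$, with $z=x-y$ and $r=|z|$, and $\iint_{\neq}$ means that the diagonal is removed. We set $\hat\mu(\xi)=\int e^{-i\xi\cdot x}\mu(\dd x)$, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and
\begin{equation}\label{eq:dist}
\dist(\mu,\nu)^2:=\int|\hat\mu-\hat\nu|^2e^{-|\xi|^2}\dd\xi .
\end{equation}
The symbol $\lesssim$ denotes inequality up to a constant which depends only on $T$, $K$, the noise and the fixed exponents. The letter $\mathsf M$ denotes a continuous local martingale started from zero, which may change from line to line. Inequalities between differentials are understood in integrated form. If $Y\geq0$ is continuous, $Y_0$ is deterministic and $\dd Y\leq f\dd t+\dd\mathsf M$ with $f\geq0$, then optional stopping gives
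\begin{equation}\label{eq:Maximal}
\PP\Big(\sup_{t\leq T}Y_t\geq R\Big)\leq\frac1R\Big(Y_0+\EE\int_0^Tf\dd t\Big).
\end{equation}

\section{Rough Transport Noise and its Dissipation}\label{sec:Noise}
The function $b$ is a bounded Bernstein function of $r^2$, so $1-b(r)=\int e^{-\lambda r^2}\varpi(\dd\lambda)$ for a probability measure $\varpi$ on $(0,\infty)$. We define
\[
C(z):=\int\frac{(\nabla\otimes\nabla-I\Delta)e^{-\lambda|z|^2}}{2\lambda(d-1)}\,\varpi(\dd\lambda).
\]
This matrix is continuous, divergence free and has a non-negative Fourier transform. We take $(\sigma_k)$ to be an orthonormal basis of its reproducing kernel space. With $e=z/r$, direct differentiation gives
\[
I-C(z)=b\,e\otimes e+\Big(b+\frac{rb'}{d-1}\Big)(I-e\otimes e).
\]
Hence the generator of the difference of two passive particles, $L:=(I-C(z)):\nabla^2$, acts on radial functions by
\begin{equation}\label{eq:L}
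L\Phi=r^{1-d}\big(r^{d-1}b\,\Phi'\big)' .
\end{equation}
From \eqref{eq:b} we read off
\begin{equation}\label{eq:bProps}
r^{2\alpha}\wedge1\lesssim b\leq1,\qquad0\leq rb'\leq2\alpha b,\qquad b(\lambda r)\leq\lambda b(r)\ \text{ for }\lambda\geq1 .
\end{equation}

We say that $\mu$ is \emph{transported with drift $v$ and viscosity $\eps\geq0$} if \eqref{eq:Weak} holds with $v$ in place of $K*\mu$ and $\frac12+\eps$ in place of $\frac12$, and $\int_0^T\langle\mu_t,|v_t|\rangle\dd t<\infty$.

\begin{lemma}\label{lem:Product}
Let $\mu,\nu$ be transported with drifts $v,v'$ and viscosities $\eps,\eps'$, from data in $\cP_1(\bR^d)$. If $\Phi\in C^2$ has bounded first and second derivatives, then
\[
\dd\iint\Phi\,\mu\nu=\iint\Big[(L+(\eps+\eps')\Delta)\Phi+\nabla\Phi\cdot\big(v(x)-v'(y)\big)\Big]\mu\nu\,\dd t+\dd\mathsf M ,
\]
where $\mathsf M$ is linear in $\Phi$ and $\dd\langle\mathsf M\rangle\leq4(\iint|\nabla\Phi|\,\mu\nu)^2\dd t$.
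\end{lemma}
\begin{proof}
Testing with approximations of $\langle x\rangle$ shows that first moments are almost surely bounded on $[0,T]$. For $\Phi=e^{i\xi\cdot z}$ the formula is It\^o's product rule, the cross variation contributing $-C(z):\nabla^2\Phi$. Fourier inversion gives it for Schwartz functions, and the general case follows by truncation and mollification. The martingale has integrands $\iint\nabla\Phi\cdot(\sigma_k(x)-\sigma_k(y))\mu\nu$, so the last bound follows from Minkowski's inequality and $C(0)=I$.
\end{proof}

In particular, if $\mu,\nu$ are solutions, $m=\mu-\nu$ and $\Phi$ is even, then
\begin{equation}\label{eq:Difference}
\dd\iint\Phi\,mm=\Big(\iint L\Phi\,mm+2\,\cN[\nabla\Phi,K]\Big)\dd t+\dd\mathsf M,
\end{equation}
where
\[
\cN[F,K]:=\iiint F(x-y)\cdot K(x-x')\,\big[\mu(\dd x)\mu(\dd x')-\nu(\dd x)\nu(\dd x')\big]m(\dd y).
\]

For $\theta\in[0,1)$ we set $h_\theta:=r^{\theta-2}\big((d-2+\theta)b+rb'\big)$. By \eqref{eq:L}, away from the origin $Lr^\theta=\theta h_\theta$ and $L\log r=h_0$. For $d=2$ this agrees with our earlier definition of $h_0$.

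\begin{lemma}\label{lem:Mixture}
There is a non-negative measure $H_\theta$ such that $h_\theta=\int e^{-\lambda r^2}H_\theta(\dd\lambda)$. For $\eta\in[0,1/4]$ and a finite signed measure $m$, write
\[
\cD^\eta_\theta(m):=\int_{\lambda\leq\eta^{-2}}\iint e^{-\lambda r^2}mm\,H_\theta(\dd\lambda)=\int g^\eta_\theta(\xi)|\hat m(\xi)|^2\dd\xi .
\]
Then $g_\theta^\eta\geq0$, and
\begin{enumerate}[label=(\roman*)]
\item if $\theta>0$, then $g^\eta_\theta(\xi)\gtrsim|\xi|^{\gamma-\theta-d}$ for $1\leq|\xi|\leq4/\eta$;
\item if $\theta=0$ and $d=2$, then $g^0_0(\xi)\gtrsim b(1/\langle\xi\rangle)$ and $g^\eta_0(\xi)\gtrsim\langle\xi\rangle^{-2\alpha}e^{-\eta^2|\xi|^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $p=1-\alpha'-\theta/2\in[(\gamma-\theta)/2,1)$ we have
\[
h_\theta=\int r^{-2p}\Big(\frac{d-2+\theta}{(1+r^2)^{\alpha'}}+\frac{2\alpha'}{(1+r^2)^{1+\alpha'}}\Big)\Pi(\dd\alpha').
\]
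As a function of $r^2$, the product $r^{-2p}(1+r^2)^{-n}$ is the Laplace transform of the convolution of $\lambda^{p-1}/\Gamma(p)$ with the Gamma law of mean $n$. For $n\leq3/2$ this law gives mass at least $1/4$ to $[0,2]$. Hence, on $\lambda>2$, the density of $H_\theta$ is bounded below by $c\lambda^{(\gamma-\theta)/2-1}$ if $\theta>0$, and by $c\int\alpha'\lambda^{-\alpha'}\Pi(\dd\alpha')$ if $\theta=0$. Now
\[
g^\eta_\theta(\xi)=c_d\int_{\lambda\leq\eta^{-2}}\lambda^{-d/2}e^{-|\xi|^2/4\lambda}H_\theta(\dd\lambda).
\]
For (i) we keep only $\lambda\in[\lambda_0,2\lambda_0]$ with $\lambda_0=2\vee(|\xi|^2/32)$. For the first bound of (ii) we integrate over $\lambda\geq2\langle\xi\rangle^2$. For the second we take $\lambda_0=2\vee(|\xi|^2\wedge\frac12\eta^{-2})$.
\end{proof}

The next lemma shows that little of this coercivity is lost when the diagonal is removed.

\begin{lemma}\label{lem:Diagonal}
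Let $\nu\in\cP(\bR^d)$ have no atoms. Let $\mu$ be the empirical measure of $N$ distinct points, or a probability measure without atoms, in which case we set $1/N=0$. If $m=\mu-\nu$ and the integrals converge absolutely, then for $\eta\in(0,1/4]$,
\[
\iint_{\neq}h_\theta\,mm\geq\cD^\eta_\theta(m)-C\frac{\eta^{\theta-2}}N-C\iint e^{-r^2/2\eta^2}h_\theta\,\mu\nu .
\]
\end{lemma}
\begin{proof}
For $\lambda\leq\eta^{-2}$, restoring the diagonal costs $1/N$, and $H_\theta([0,\eta^{-2}])\leq e\,h_\theta(\eta)\lesssim\eta^{\theta-2}$. For $\lambda>\eta^{-2}$ we discard the non-negative terms $\mu\mu$ and $\nu\nu$. In the cross term we use $e^{-\lambda r^2}\leq e^{-r^2/2\eta^2}e^{-\lambda r^2/2}$ and $h_\theta(r/\sqrt2)\lesssim h_\theta(r)$.
\end{proof}

\section{Well-Posedness and Stability for General Kernels}\label{sec:General}
In this section $K$ satisfies \eqref{eq:K}. The coefficients of \eqref{eq:IPS} are continuous on the set of distinct configurations. By Skorokhod's theorem and localisation, a weak solution therefore exists until the first collision or explosion. We fix $\theta'\in(0,\beta+\gamma-1)$ and set $k:=b\,r^{\theta'-2}$, with $k(0)=0$. By \eqref{eq:bProps}, for every $\eps>0$,
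\begin{equation}\label{eq:Absorb}
r^{\beta-1}\leq\eps k+C_\eps,\qquad r>0 .
\end{equation}

\subsection{Close Pairs}
\begin{lemma}\label{lem:Pairs}
Solutions of \eqref{eq:IPS} started from distinct points neither collide nor explode. Let each of $\mu,\nu$ be either the empirical measure of a particle system or a solution satisfying \eqref{eq:Class} with data in $\cP_1(\bR^d)$. Then $\EE\int_0^T\iint k\,\mu_t\nu_t\dd t\lesssim1$.
\end{lemma}
\begin{proof}
For $\delta\in(0,1]$ let $\varphi_\delta=(r^2+\delta^2)^{\theta'/2}$ and $k_\delta=b\,(r^2+\delta^2)^{\theta'/2-1}$. By \eqref{eq:L} and $d\geq2$,
\[
L\varphi_\delta=\theta'(r^2+\delta^2)^{\theta'/2-1}\Big(db+rb'-(2-\theta')\frac{br^2}{r^2+\delta^2}\Big)\geq(\theta')^2k_\delta .
\]
Distinguishing the cases $r'\geq r$ and $r'<r$, we find for every $r'>0$ that
\[
|\nabla\varphi_\delta|\,(r')^\beta\leq r^{1+\beta}(r^2+\delta^2)^{\theta'/2-1}+(r')^{\theta'-1+\beta}\leq\eps k_\delta+C_\eps+(r')^{\beta-1},
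\]
where we used $1+\beta>2\alpha$. Put $J(\mu)=\EE\int_0^T\iint_{\neq}r^{\beta-1}\mu\mu\dd t$. We apply Lemma~\ref{lem:Product} to $\varphi_\delta-\varphi_1$, which is bounded by one, noting that $L\varphi_1$ and $\nabla\varphi_1$ are bounded. Absorbing the term $\eps k_\delta$ and letting $\delta\to0$ gives
\begin{equation}\label{eq:Pairs}
\EE\int_0^T\iint k\,\mu\nu\dd t\lesssim1+J(\mu)+J(\nu).
\end{equation}
If $J(\mu)<\infty$, then \eqref{eq:Pairs} with $\nu=\mu$, together with \eqref{eq:Absorb}, shows that $J(\mu)\lesssim1$. This proves the bound for solutions satisfying \eqref{eq:Class}.

For particles the same argument applies up to the first time $\tau_n$ at which two of them are within $1/n$, with a bound independent of $n$. In particular the drifts are integrable and there is no explosion. Consider
\[
\Psi_t=\iint_{\neq}\log\big(\sqrt{1+r^2}/r\big)\mu^N_t\mu^N_t\geq0 .
\]
Since $h_0\geq0$ and $r^{-1}(r')^\beta\leq r^{\beta-1}+(r')^{\beta-1}$, the drift of $\Psi$ is at most $C(1+\iint_{\neq}r^{\beta-1}\mu^N\mu^N)$. Hence $\EE\Psi_{\tau_n\wedge T}\leq\Psi_0+C$. As $\Psi_{\tau_n}\geq N^{-2}\log n$, we get $\PP(\tau_n\leq T)\to0$. Thus there are no collisions, $J(\mu^N)\lesssim1$, and \eqref{eq:Pairs} gives the remaining cases.
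\end{proof}

\subsection{Stability in the Energy Distance}
\begin{proposition}\label{prop:Stability}
The estimates \eqref{eq:Dobrushin} hold for all solutions which satisfy \eqref{eq:Class} and have data in $\cP_1(\bR^d)$.
\end{proposition}
\begin{proof}
Let $\nu$ be such a solution. Let $\mu$ be either another one, in which case $1/N=0$, or an empirical measure. We take $\theta'<\theta$ so small that $\theta-\theta'\geq4\kappa$, and put $m=\mu-\nu$ and $Y=\rho_\theta(\mu,\nu)^2$.

We apply \eqref{eq:Difference} to $(r^2+\delta^2)^{\theta/2}$ and let $\delta\to0$. The drift terms vanish when $x=y$, and are otherwise dominated thanks to Lemma~\ref{lem:Pairs}. The local martingales then converge uniformly in probability, so their limit is a local martingale. With $F=\nabla r^\theta$ and $F(0)=0$ we obtain
\begin{equation}\label{eq:dY}
\dd Y=-\Big(\theta\iint_{\neq}h_\theta\,mm+2\,\cN[F,K]\Big)\dd t+\dd\mathsf M .
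\end{equation}
For $\eta\in(0,1/4]$ we introduce the error term
\[
f:=\frac{\eta^{\theta-2}}N+\eta^{\theta-\theta'}\Big(1+\iint k\,(\mu+\nu)(\mu+\nu)\Big).
\]
Since $h_\theta\lesssim r^{\theta-\theta'}k$, Lemma~\ref{lem:Diagonal} gives
\begin{equation}\label{eq:Diss}
\iint_{\neq}h_\theta\,mm\geq\cD^\eta_\theta(m)-Cf .
\end{equation}

\emph{Step 1: small scales.} Let $\chi$ be a radial Schwartz function of integral one whose Fourier transform is supported in the unit ball. Let $F^\eta,K^\eta$ be the convolutions of $F,K$ with $\eta^{-d}\chi(\cdot/\eta)$. Then
\[
|K^\eta(z)|\lesssim(|z|+\eta)^\beta,\qquad|K-K^\eta|(z)\lesssim|z|^\beta\big(1\wedge\eta/|z|\big),
\]
and the same bounds hold for $F$ with $\theta-1$ in place of $\beta$. We compare the integrands of $\cN[F,K]$ and $\cN[F^\eta,K^\eta]$. Both vanish if $x=y$, because $F^\eta$ is odd. The set $\{x=x'\}$ has mass $1/N$, and there the difference is $O(\eta^{\theta-1+\beta})$. Elsewhere, with $\varrho=|x-y|\wedge|x-x'|$, the difference is at most
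\[
C\varrho^{\theta-1+\beta}(\eta/\varrho)^{\theta-\theta'}\lesssim\eta^{\theta-\theta'}\big(1+k(x-y)+k(x-x')\big).
\]
Therefore $|\cN[F,K]-\cN[F^\eta,K^\eta]|\lesssim f$.

\emph{Step 2: large scales.} A dyadic decomposition of $K$ and \eqref{eq:K} give $|\hat K(\xi)|\lesssim|\xi|^{-d-\beta}$. Also $|\hat F(\xi)|\lesssim|\xi|^{1-d-\theta}$. Both bounds are locally integrable. For $j\in\mathbf Z$ let $A_j=\{2^j\leq|\xi|<2^{j+1}\}$ and
\[
m_j^2:=2^{-jd}\int_{A_j}|\hat m|^2,\qquad\text{so that}\qquad\int_{A_j}|\hat m|\lesssim2^{jd}m_j .
\]
Put $S(p)=\sum_{2^j\leq2/\eta}2^{jp}m_j$. We decompose
\[
\cN[F^\eta,K^\eta]=\int(F^\eta*m)\cdot(K^\eta*m)\dd\nu+\int(F^\eta*m)\cdot(K^\eta*\mu)\dd m .
\]
The first term is at most $\|F^\eta*m\|_{L^\infty}\|K^\eta*m\|_{L^\infty}\lesssim S(1-\theta)S(-\beta)$. Since $|\hat\mu|\leq1$, the second is at most
\[
C\iint_{|\xi|,|\xi'|\leq2/\eta}|\xi|^{1-d-\theta}|\xi-\xi'|^{-d-\beta}|\hat m(\xi)||\hat m(\xi')|\dd\xi\dd\xi' .
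\]
The contribution of $A_j\times A_{j'}$ is at most $C2^{j(1-\theta)}m_j\,2^{-j'\beta}m_{j'}$. For $|j-j'|\geq2$ this follows from $|\xi-\xi'|\gtrsim2^{j'}$. For $|j-j'|\leq1$ it follows from Young's inequality and $\int_{|\zeta|\lesssim2^j}|\zeta|^{-d-\beta}\dd\zeta\lesssim2^{-j\beta}$. Thus
\[
|\cN[F^\eta,K^\eta]|\lesssim S(1-\theta)S(-\beta).
\]
The conditions on $\theta$ say exactly that both exponents $p=1-\theta$ and $p=-\beta$ lie in $(0,(\gamma-\theta)/2)$. Moreover, by Lemma~\ref{lem:Mixture}(i),
\[
\sum_j2^{-j\theta}m_j^2\lesssim Y,\qquad\sum_{1\leq2^j\leq2/\eta}2^{j(\gamma-\theta)}m_j^2\lesssim\cD^\eta_\theta(m).
\]
Splitting the sum at a large fixed index and using the Cauchy--Schwarz inequality gives $S(p)^2\leq\eps\cD^\eta_\theta(m)+C_\eps Y$ for every $\eps>0$.

\emph{Step 3: conclusion.} Inserting \eqref{eq:Diss} and Steps 1 and 2 into \eqref{eq:dY} gives
\[
\dd Y\leq C(Y+f)\dd t+\dd\mathsf M .
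\]
By Lemma~\ref{lem:Pairs}, $\EE\int_0^Tf\dd t\lesssim\eta^{\theta-2}/N+\eta^{\theta-\theta'}$. We apply \eqref{eq:Maximal} to $e^{-Ct}Y_t$ and integrate the tail bound, which yields
\[
\EE\sup_{t\leq T}Y_t^{1/2}\lesssim\big(Y_0+\eta^{\theta-2}/N+\eta^{\theta-\theta'}\big)^{1/2}.
\]
It remains to take $\eta=N^{-1/2}/4$ for particles, and to let $\eta\to0$ for two solutions.
\end{proof}

\section{Uniqueness for Logarithmic Interactions}\label{sec:Log}
In this section and the next $d=2$ and $K$ is given by \eqref{eq:Log}. We write $G(z)=z/|z|^2$, and $\cD(m)=\cD^0_0(m)$ for signed measures. We note that $r^{-\gamma}\lesssim1+h_0$.

\begin{lemma}\label{lem:Energy}
Particle systems exist from all distinct initial points. They satisfy
\[
\EE\int_0^T\cD(\mu^N_t)\dd t+\sup_{R>0}R\,\PP\Big(\sup_{t\leq T}\cV(\mu^N_t)\geq R\Big)\lesssim1+\cV(\mu^N_0).
\]
\end{lemma}
\begin{proof}
Let $\cE=-\iint_{\neq}\log r\,\mu^N\mu^N$ and $G_i=\frac1N\sum_{j\neq i}G(X^i-X^j)$. Until a collision or explosion, It\^o's formula gives
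\begin{equation}\label{eq:dE}
\dd\cE=-\Big(\cD(\mu^N)+\frac2N\sum_iG_i\cdot MG_i\Big)\dd t+\dd\mathsf M,
\end{equation}
and the sum is non-negative. The drift of $\langle\mu^N,|x|^2\rangle$ is $2+\iint_{\neq}z\cdot K(z)\mu^N\mu^N$, which is bounded. The quantity $\tilde\cV=\cE+3\langle\mu^N,|x|^2\rangle$ lies between $\cV(\mu^N)$ and $3\cV(\mu^N)$, and satisfies $\dd\tilde\cV+\cD(\mu^N)\dd t\leq C\dd t+\dd\mathsf M$. Optional stopping gives both bounds. They exclude collisions and explosion, since either would make $\tilde\cV$ infinite.
\end{proof}

We regularise the logarithm by the radial function $\Phi_\delta$ with $\Phi_\delta'=(1-e^{-r^2/\delta^2})/r$ and $\Phi_\delta-\log r\to0$ at infinity. Then
\begin{equation}\label{eq:LPhi}
\Delta\Phi_\delta=2\delta^{-2}e^{-r^2/\delta^2},\qquad L\Phi_\delta=h_0+\big(2\delta^{-2}b-h_0\big)e^{-r^2/\delta^2}.
\end{equation}
For $m$ of total mass zero we set
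\[
Y^\delta(m):=-\iint\Phi_\delta\,mm=\frac1{2\pi}\int\frac{e^{-\delta^2|\xi|^2/4}}{|\xi|^2}|\hat m|^2\dd\xi,\qquad Y(m):=\sup_{\delta>0}Y^\delta(m).
\]

\begin{proposition}\label{prop:Unique}
Let $\mu,\nu$ be solutions of finite energy on the same basis, with $\mu_0=\nu_0$, and let $\Omega=\mu+\nu$. Then $\mu=\nu$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $b(r)\gtrsim(\log\frac1r)^{-a}$ near zero for some $a\in(0,1/2)$;
\item $\int_0^T\|\Omega_t\|_{L^2}^q\dd t<\infty$ almost surely for some $q>\gamma/(\gamma-1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $m=\mu-\nu$. Let $\tau$ be the first time at which $\cV(\mu_t)+\cV(\nu_t)+\int_0^t\cD(\Omega)\dd t'$, or in case (b) $\int_0^t\|\Omega\|^q_{L^2}\dd t'$, exceeds $R$. By positive definiteness $\cD(\Omega)\leq2\cD(\mu)+2\cD(\nu)$, so $\PP(\tau<T)\to0$ as $R\to\infty$. We work on $[0,\tau)$ and allow constants to depend on $R$. In particular $Y=Y(m)$ is bounded.

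\emph{Step 1: the noise term.} By \eqref{eq:Difference} and \eqref{eq:LPhi},
\begin{equation}\label{eq:dYdelta}
\dd Y^\delta\leq\big(-\cD(m)+f_\delta+2|\cN_\delta|\big)\dd t+\dd\mathsf M,\qquad f_\delta:=\iint\big(h_0+2\delta^{-2}b\big)e^{-r^2/\delta^2}\,\Omega\Omega,
\end{equation}
where $\cN_\delta=\cN[\nabla\Phi_\delta,K]$. By \eqref{eq:bProps}, the part of $f_\delta$ which contains $b$ is at most
\[
C\,b(\delta)\int e^{-\delta^2|\xi|^2/2}|\hat\Omega|^2\dd\xi .
\]
For $\delta\leq1$ we have $b(\delta)e^{-\delta^2|\xi|^2/2}\lesssim b(1/\langle\xi\rangle)$, and $b(\delta)\to0$. Lemma~\ref{lem:Mixture}(ii) and dominated convergence show that $f_\delta\lesssim\cD(\Omega)$, and that $f_\delta\to0$ whenever $\cD(\Omega)<\infty$.

\emph{Step 2: a dyadic bound.} With $\zeta=\nabla\Phi_\delta*m$, the oddness of $K$ gives
\[
\cN_\delta=\frac12\iint K(x-x')\cdot\big(\zeta(x)-\zeta(x')\big)m(\dd x)\Omega(\dd x').
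\]
The integrand is bounded and continuous off the diagonal, which is a null set. We may therefore mollify $m$ and $\Omega$, pass to Fourier variables and remove the mollification afterwards. We have $|\hat\zeta(\xi)|\lesssim|\hat m(\xi)|/|\xi|$ and
\[
|\hat K(\xi_1)+\hat K(\xi_2)|\lesssim\Big|\frac{\xi_1}{|\xi_1|^2}+\frac{\xi_2}{|\xi_2|^2}\Big|=\frac{|\xi_1+\xi_2|}{|\xi_1||\xi_2|}.
\]
Writing $w=|\hat m|/|\xi|$ and $u=|\hat\Omega|/|\xi|$, we obtain, uniformly in $\delta$,
\[
|\cN_\delta|\lesssim\iint|\xi_1+\xi_2|\,w(\xi_1+\xi_2)\,w(\xi_1)\,u(\xi_2)\dd\xi_1\dd\xi_2 .
\]
Let $B_0=\{|\xi|\leq1\}$ and $B_j=\{2^{j-1}<|\xi|\leq2^j\}$ for $j\geq1$. Set
\[
w_j=\|w\|_{L^2(B_j)},\qquad\tilde w_j=\sum_{|i-j|\leq2}w_i,\qquad u_j=\|u\|_{L^2(B_j)}\ (j\geq1),\qquad u_0=1 .
\]
Then $\sum_jw_j^2\lesssim Y$, $\|w\|_{L^1(B_j)}\lesssim2^jw_j$ and $\|u\|_{L^1(B_j)}\lesssim2^ju_j$ for all $j\geq0$. Among the blocks containing the three frequencies, the two highest have indices which differ by at most two. We apply Young's inequality with the lowest block in $L^1$, choosing that of $u$ in case of a tie. This gives $|\cN_\delta|\lesssim T_1+T_2$, where
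\[
T_1=\sum_{j\geq0}2^j\tilde w_j^2\sum_{i\leq j}2^iu_i,\qquad T_2=\sum_{j\geq1}2^ju_j\tilde w_j\sum_{i\leq j}2^iw_i .
\]

\emph{Step 3: case (a).} Here we use the sign of the vorticity. Since $e^{-4^jr^2}\lesssim(1+\log_+\frac1r)/(1+j)$,
\begin{equation}\label{eq:Majda}
u_j^2\lesssim\iint e^{-4^jr^2}(\mu\mu+\nu\nu)\lesssim\frac1{1+j}.
\end{equation}
Put $d_j=2^j(1+j)^{-a/2}w_j$ and $e_j=2^j(1+j)^{-a/2}u_j$, and define $\tilde d_j$ from $\tilde w_j$ in the same way. By Lemma~\ref{lem:Mixture}(ii),
\[
\sum_jd_j^2\lesssim\cD(m)+Y,\qqu\,\sum_{j\geq1}e_j^2\lesssim\cD(\Omega).
\]
By \eqref{eq:Majda}, $T_1\lesssim\sum_j(1+j)^{a-1/2}\tilde d_j^2$. We split the inner sum of $T_2$ at $i=j-\log_2(1+j)$. The lower part of that sum is at most $C2^j(1+j)^{-1}Y^{1/2}$, so its contribution to $T_2$ is at most
\[
CY^{1/2}\sum_{j\geq1}(1+j)^{a-1}e_j\tilde d_j\leq\eps\big(\cD(m)+Y\big)+C_\eps\cD(\Omega)Y .
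\]
For the upper part we use \eqref{eq:Majda} again. Its contribution is at most
\[
C\sum_j(1+j)^{a-1/2}\,\tilde d_j\!\!\sum_{j-\log_2(1+j)<i\leq j}\!\!d_i\lesssim\sum_j\frac{\log(2+j)}{(1+j)^{1/2-a}}\,d_j^2 .
\]
Because $a<1/2$ the weights tend to zero. This sum and $T_1$ are therefore at most $\eps\cD(m)+C_\eps Y$. Altogether
\begin{equation}\label{eq:Nonlinear}
2|\cN_\delta|\leq\cD(m)+A'Y,
\end{equation}
with $A'=C(1+\cD(\Omega))$.

\emph{Step 4: case (b).} Now $\sum_{j\geq1}4^ju_j^2\lesssim\|\Omega\|_{L^2}^2$. Hence for every $\eps>0$,
\[
T_1+T_2\lesssim_\eps(1+\|\Omega\|_{L^2})\sum_j2^{j(1+\eps)}w_j^2 .
\]
By Lemma~\ref{lem:Mixture}(ii), $\sum_j2^{j\gamma}w_j^2\lesssim\cD(m)+Y$. We choose $\eps$ so that $\gamma/(\gamma-1-\eps)=q$. The inequalities of H\"older and Young then give \eqref{eq:Nonlinear} with $A'=C(1+\|\Omega\|_{L^2}^q)$.

\emph{Step 5: conclusion.} Let $A_t=\int_0^tA'$, which is bounded up to time $\tau$. From \eqref{eq:dYdelta} and \eqref{eq:Nonlinear},
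\[
\EE\big[e^{-A_{t\wedge\tau}}Y^\delta(m_{t\wedge\tau})\big]\leq\EE\int_0^{\tau\wedge T}\big(A'(Y-Y^\delta)+f_\delta\big)\dd t' .
\]
The right hand side vanishes as $\delta\to0$, by dominated convergence. Thus $m_{t\wedge\tau}=0$, and we let $R\to\infty$.
\end{proof}

\section{Point Vortices and Vortex Sheets}\label{sec:Sheets}
In this section we work under the hypotheses of Theorem~\ref{th:Sheets}. Decreasing $\vartheta$ if necessary, we assume $\vartheta\in(4\alpha,1)$ and set
\[
s:=1-\frac\vartheta2\in\Big(\frac12,\gamma-1\Big),\qquad s':=1-\alpha-s,\qquad q:=\frac\gamma s>\frac\gamma{\gamma-1}.
\]
We shall compare the particles with bounded, viscous approximations of the limit.

\subsection{Viscous Approximations}
We recall the linear theory. Let $v$ be bounded, predictable and divergence free, let $\eps>0$ and $\omega_0\in L^2$. Then the equation
\[
\dd\omega=\big((\tfrac12+\eps)\Delta\omega-v\cdot\nabla\omega\big)\dd t-\sum_k\sigma_k\cdot\nabla\omega\dd W^k
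\]
has a unique solution with paths in $C([0,T];L^2)\cap L^2([0,T];H^1)$ \cite{KR}. It\^o's formula holds for $\int g(\omega_t)\dd x$ when $g\in C^2$, $g''$ is bounded and $g(0)=g'(0)=0$ \cite{Kry}. Since the $\sigma_k$ are divergence free and $C(0)=I$, it reads
\[
\int g(\omega_t)+\eps\int_0^t\int g''(\omega)|\nabla\omega|^2=\int g(\omega_0).
\]
Consequently a bounded probability density remains one, and its $L^2$ and $L^\infty$ norms are non-increasing along every path.

For $\delta\in(0,1/2)$ we let $\omega_0^\delta$ be the convolution of $\mu_0$ with a Gaussian of variance $\delta^2$, and set
\[
K^\delta(z):=K(z)\big(e^{-\delta^8r^2}-e^{-\delta^{-8}r^2}\big).
\]
We let $\omega^\delta$ be the solution with $\eps=\delta^3$ and $v=K^\delta*\omega^\delta$. As $K^\delta$ is divergence free and belongs to $L^2$, the $L^2$ energy estimate for differences makes the Picard iteration converge along every path. So $\omega^\delta$ exists and is determined by the noise. The Fourier transform of $K^\delta$ is bounded by $|\hat K|$. Splitting the convolutions into near and far parts, we also find
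\begin{equation}\label{eq:Approx}
\|\omega^\delta_t\|_{L^\infty}\lesssim\delta^{-2},\qquad\||G|*\omega^\delta_t\|_{L^\infty}\lesssim\delta^{-1},\qquad\|(K-K^\delta)*\omega^\delta_t\|_{L^\infty}\lesssim\delta^2 .
\end{equation}

\begin{lemma}\label{lem:Smoothing}
The random variables $\int_0^T\|\omega^\delta_t\|_{L^2}^q\dd t$, $\delta\in(0,1/2)$, are tight.
\end{lemma}
\begin{proof}
Write $\omega=\omega^\delta$ and $\cR=\iint r^{-\vartheta}\omega\omega=c\|\omega\|^2_{\dot H^{-s}}$. By \eqref{eq:Frostman}, $\cR_0$ is bounded uniformly in $\delta$. We apply Lemma~\ref{lem:Product} to $\Phi=(r^2+\ell^2)^{-\vartheta/2}$ and let $\ell\to0$. The viscous term is non-positive, because $\Phi$ is positive definite. Since $\int L\Phi=0$,
\[
\iint L\Phi\,\omega\omega=-\frac12\int L\Phi(z)\,\|\omega(\cdot+z)-\omega\|_{L^2}^2\dd z .
\]
We can pass to the limit here because $\omega\in L^2([0,T];H^1)$. We can do so in the drift and martingale terms because $\omega$ is bounded and $\vartheta<1$. By \eqref{eq:L} and \eqref{eq:bProps},
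\[
Lr^{-\vartheta}=\vartheta r^{-\vartheta-2}(\vartheta b-rb')\geq\vartheta(\vartheta-2\alpha)\,b\,r^{-\vartheta-2},
\]
which is comparable to $r^{-2-2s'}$ for $r\leq1$. The noise term is therefore at most $-c\|\omega\|_{\dot H^{s'}}^2+C\|\omega\|_{L^2}^2$.

For the drift we use $|v(x)-v(y)|\lesssim|x-y|\,(\mathcal M(x)+\mathcal M(y))$, where $\mathcal M$ is the maximal function of $|\nabla v|$ and $\|\mathcal M\|_{L^2}\lesssim\|\omega\|_{L^2}$. The drift term is thus at most
\[
C\|\omega\|_{L^2}^2\,\|r^{-\vartheta}*\omega\|_{L^\infty}\lesssim\|\omega\|_{L^2}^2\int|\xi|^{-2s}|\hat\omega|\dd\xi\lesssim\cR^{1-1/2s}\|\omega\|_{L^2}^{1+1/s}.
\]
In the last step we split the integral at $|\xi|^s=\|\omega\|_{L^2}/\cR^{1/2}$ and used $s\in(1/2,1)$. By interpolation $\|\omega\|_{L^2}^q\lesssim\cR^{s'/s}\|\omega\|_{\dot H^{s'}}^2$, and we have $q>1+1/s>2$. Hence, up to the time $\tau_R$ at which $\cR$ reaches $R$,
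\[
\dd\cR+c_R\|\omega\|_{L^2}^q\dd t\leq C_R\dd t+\dd\mathsf M ,
\]
with constants independent of $\delta$. It follows that
\[
\PP(\tau_R\leq t_0)\leq\frac{\cR_0+C_Rt_0}R,\qquad c_R\,\EE\int_0^{t_0\wedge\tau_R}\|\omega\|^q_{L^2}\dd t\leq\cR_0+C_Rt_0 .
\]
We make the first quantity small by choosing $R$ large and then $t_0$ small. Finally, the $L^2$ norm is non-increasing, so the integral over $[0,T]$ is at most $T/t_0$ times that over $[0,t_0]$.
\end{proof}

\subsection{The Modulated Energy}
\begin{proposition}\label{prop:Modulated}
For particle systems as in Theorem~\ref{th:Sheets} and every $\eps>0$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\PP\Big(\sup_{t\leq T}\dist(\mu^N_t,\omega^\delta_t)>\eps\Big)=0 .
\]
\end{proposition}
\begin{proof}
Fix $\delta$ and write $\mu=\mu^N$, $\omega=\omega^\delta$, $m=\mu-\omega$, $u=K*\omega$ and $\eta=N^{-1/4}$. We denote by $f^N$ any non-negative process with $\EE\int_0^Tf^N\dd t\to0$ as $N\to\infty$ for fixed $\delta$. The constants $C$ do not depend on $\delta$. The modulated energy is
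\[
\mathcal F:=-\iint_{\neq}\log r\,mm=\cE+2\iint\log r\,\mu\omega-\iint\log r\,\omega\omega .
\]

\emph{Step 1: evolution.} We use \eqref{eq:dE}, in which the sum now vanishes. For the other two terms we apply Lemma~\ref{lem:Product} to $\Phi_\ell$ and let $\ell\to0$. This is justified because $\omega$ is bounded, so that $|\nabla\Phi_\ell-G|*\omega$ and $|L\Phi_\ell-h_0|*\omega$ tend to zero uniformly. By \eqref{eq:LPhi} and \eqref{eq:Approx}, the viscous terms are at most $4\pi\delta^3\|\omega\|_{L^\infty}\leq C\delta$. Replacing the drift of $\omega$ by $u$ also costs at most $C\delta$.

Since $M$ is antisymmetric, $u\cdot(G*\omega)=0$ and $(K*\mu)\cdot(G*\omega)=-u\cdot(G*\mu)$. The drift terms therefore combine into a commutator, and we obtain
\begin{equation}\label{eq:dF}
\dd\mathcal F\leq\Big(-\iint_{\neq}h_0\,mm-\iint_{\neq}\mathsf k\,mm+C\delta\Big)\dd t+\dd\mathsf M,
\end{equation}
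where $\mathsf k(x,y):=G(x-y)\cdot(u(x)-u(y))$.

\emph{Step 2: coercivity.} By Lemma~\ref{lem:Diagonal} and the boundedness of $\omega$,
\[
\iint_{\neq}h_0\,mm\geq\cD^\eta_0(m)-f^N .
\]
The function $\Phi_\eta-\log r$ is non-negative and has integral $O(\eta^2)$, while $\Phi_\eta(0)=\log\eta+O(1)$. Hence there are constants $c_N\to0$, depending on $\delta$, such that $\mathcal F+c_N\geq Y^\eta(m)$.

\emph{Step 3: the commutator.} Define $m_\eta$ by $\hat m_\eta=e^{-\eta^2|\xi|^2}\hat m$, and let $\mathsf k_\eta$ be the same mollification of $\mathsf k$ in both variables. The field $u$ is bounded and $3/4$-H\"older continuous, with a norm $C_\delta$. Treating $r\leq\eta$ and $r>\eta$ separately, we get
\[
|\mathsf k_\eta|\lesssim C_\delta\,\eta^{-1/4},\qquad|\mathsf k-\mathsf k_\eta|\lesssim C_\delta\,\eta^{3/4}/r .
\]
Since $r^{-1}\lesssim1+h_0$, Lemma~\ref{lem:Energy} shows that $|\iint_{\neq}\mathsf k\,mm-\iint\mathsf k\,m_\eta m_\eta|\leq f^N$.

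Let $w=G*m_\eta$, so that $2\pi m_\eta w=\nabla\cdot(w\otimes w-\frac12|w|^2I)$. By integration by parts and the embedding $\dot H^{1/2}\subset L^4$,
\[
\Big|\iint\mathsf k\,m_\eta m_\eta\Big|=2\Big|\int u\cdot w\,m_\eta\Big|\lesssim\|\nabla u\|_{L^2}\|w\|_{L^4}^2\lesssim\|\omega\|_{L^2}\int\frac{|\hat m_\eta|^2}{|\xi|}\dd\xi .
\]
By H\"older's inequality and Lemma~\ref{lem:Mixture}(ii), the last integral is at most
\[
C\,Y^\eta(m)^{1-1/\gamma}\big(Y^\eta(m)+\cD^\eta_0(m)\big)^{1/\gamma}.
\]
Young's inequality then gives
\[
\Big|\iint_{\neq}\mathsf k\,mm\Big|\leq\cD^\eta_0(m)+A'\,Y^\eta(m)+f^N,\qquad A':=C\big(1+\|\omega\|_{L^2}^q\big).
\]

\emph{Step 4: conclusion.} Let $A_t=\int_0^tA'$. By \eqref{eq:dF} and Steps 2 and 3, the non-negative process $e^{-A}(\mathcal F+c_N)$ has drift at most $f^N+C\delta$. The assumptions on the initial data give $\mathcal F_0\to Y(\mu_0-\omega^\delta_0)$ as $N\to\infty$. Since $\dist(\mu,\omega)^2\lesssim Y^\eta(m)$, the bound \eqref{eq:Maximal} yields, for every $R>0$,
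\[
\limsup_{N\to\infty}\PP\Big(\sup_{t\leq T}\dist(\mu^N_t,\omega^\delta_t)>\eps\Big)\leq\PP(A_T>R)+\frac{Ce^R}{\eps^2}\big(Y(\mu_0-\omega_0^\delta)+\delta\big).
\]
The last term vanishes as $\delta\to0$. By Lemma~\ref{lem:Smoothing}, the first vanishes as $R\to\infty$, uniformly in $\delta$.
\end{proof}

\section{Proofs of Main Results}\label{sec:Proofs}
We shall use the Yamada--Watanabe theorem in the general form of \cite{Kur}: if a solution exists on some basis and pathwise uniqueness holds, within a class defined by the joint law of $(\mu,W)$, then the solution is determined by the noise. Existence is provided by the following lemma.

\begin{lemma}\label{lem:Compact}
Let $K$ be continuous away from the origin, with $|K|\lesssim1+r^{-1}$. Consider particle systems such that $\mu^N_0\to\mu_0$ weakly and, for some $p>1$,
\begin{equation}\label{eq:Uniform}
\sup_N\EE\int_0^T\iint_{\neq}r^{-p}\mu^N_t\mu^N_t\dd t<\infty .
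\end{equation}
Then the laws of $(\mu^N,(W^k)_k)$ are tight in the space of continuous paths. Every limit point is a solution from $\mu_0$, and satisfies \eqref{eq:Uniform} with the diagonal included. If all limit points satisfy $\mu=S(W)$ for a single measurable map $S$, then $\mu^N-S(W)\to0$ in the sense of \eqref{eq:Convergence}.
\end{lemma}
\begin{proof}
The martingale part of each $X^i$ is a standard Brownian motion. By Jensen's inequality and \eqref{eq:Uniform}, the $p$-th powers of the $L^p(\PP\otimes\dd t)$ norms of the drifts have bounded average over $i$. The averages of the laws of the $X^i$ are therefore tight on path space, which gives the tightness of $\mu^N$.

For each $n$ the functional $\int_0^T\iint(r^{-p}\wedge n)\mu\mu\dd t$ is continuous, and the diagonal contributes $nT/N$ to it. So the bound passes to the limit. The region $r\leq\eps$ contributes $O(\eps^{p-1})$ in mean to the non-linear term of \eqref{eq:Weak}, both for $\mu^N$ and for the limit, and hence this term converges. Each stochastic integral converges because its integrand is a bounded continuous function of $\mu^N_t$ \cite{KP}. The tails in $k$ are uniformly small, because $\sum_k|\sigma_k|^2$ converges locally uniformly by Dini's theorem. The independence of the increments of $W$ from the past is preserved in the limit, so the limit is a solution on its natural basis.

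Finally, the law of $W$ does not depend on $N$, so $S$ can be approximated in probability by continuous maps. Thus $(\mu^N,S(W))$ converges in law to $(S(W),S(W))$, which is the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:General}]
Particle systems exist by Lemma~\ref{lem:Pairs}, which also gives \eqref{eq:Uniform} with $p=1-\beta$. Approximating $\mu_0$ by configurations of distinct points, Lemma~\ref{lem:Compact} produces a solution which satisfies \eqref{eq:Class}. Proposition~\ref{prop:Stability} gives \eqref{eq:Dobrushin}, and in particular pathwise uniqueness. The solution is then determined by the noise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Delort}]
Admissible initial configurations exist, for example by independent sampling. For any such sequence, Lemma~\ref{lem:Energy} gives \eqref{eq:Uniform} with $p=\gamma$. The truncation argument of Lemma~\ref{lem:Compact} transfers both bounds of Lemma~\ref{lem:Energy} to any limit point, which is therefore a solution of finite energy. By Proposition~\ref{prop:Unique}(a), such solutions are pathwise unique and hence determined by the noise. The last part of Lemma~\ref{lem:Compact} gives \eqref{eq:Convergence}.
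\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Sheets}]
The assumptions imply $\sup_N\cV(\mu_0^N)<\infty$. As above, any limit point $(\mu,W)$ is a solution of finite energy. Since $\omega^\delta$ is a function of $W$, the pair $(\mu^N,\omega^\delta)$ converges in law to $(\mu,\omega^\delta)$ along the same subsequence. Proposition~\ref{prop:Modulated} then shows that $\sup_t\dist(\mu_t,\omega_t^\delta)\to0$ in probability as $\delta\to0$. Therefore $\mu$ is determined by the noise and does not depend on the subsequence, and Lemma~\ref{lem:Compact} gives \eqref{eq:Convergence}. Lemma~\ref{lem:Smoothing} and lower semicontinuity give $\int_0^T\|\mu_t\|_{L^2}^q\dd t<\infty$ almost surely. Uniqueness follows from Proposition~\ref{prop:Unique}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Sharp}]
Since $K$ is odd, the non-linear term in \eqref{eq:Weak} is at most $C\|\nabla^2\varphi\|_{L^\infty}\iint r^{1+\beta}\mu\mu$. By localisation, second moments stay finite and we may test against $x$ and $|x|^2$. The variance $V=\frac12\iint r^2\mu\mu$ then satisfies
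\[
\dd V=\iint\big(db+rb'-r^{1+\beta}\big)\mu\mu\,\dd t+\dd\mathsf M .
\]
Because $1+\beta<2\alpha$, the integrand is negative for small $r>0$, and so it is at most $Cr^2$ everywhere. Since $V_0=0$, the bound \eqref{eq:Maximal} applied to $e^{-Ct}V_t$ gives $V\equiv0$. Thus $\mu_t$ is a Dirac mass, and $\mu$ solves \eqref{eq:MKV} with $K=0$.

Let $\nu$ be the solution with $K=0$ and $\nu_0=\delta_0$ given by Theorem~\ref{th:General}. It has no atoms at almost every time. We claim that $\EE[\mu_t\,|\,W]=\nu_t$, so that $\mu$ cannot be a function of $W$. As in \cite{LJR}, let $Z$ be the stochastic exponential of $\sum_{k\leq n}\int_0^Tg_k\dd W^k$, with $g_k$ bounded and deterministic. Both $\EE[Z\mu_t]$ and $\EE[Z\nu_t]$ solve the Fokker--Planck equation with diffusion $\frac12\Delta$ and bounded drift $\sum_kg_k\sigma_k$. By Duhamel's formula in total variation they coincide. Such $Z$ span a dense subspace of the square integrable functions of $W$, which proves the claim.
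\end{proof}

\section{Applications to Homogeneous Interaction Kernels}\label{sec:Applications}
We conclude by specifying the noise that our results require in some classical models.
\begin{enumerate}[label=(\roman*)]
\item \textbf{Biot--Savart law.} Let $K(z)=z^\perp/(2\pi|z|^2)$. Theorem~\ref{th:Delort} applies to every compactly supported probability measure in $H^{-1}$, with any logarithmic field of exponent $a<1/2$. A vortex sheet with bounded non-negative density on a bounded Lipschitz curve satisfies \eqref{eq:Frostman} for all $\vartheta<1$. Theorem~\ref{th:Sheets} therefore applies to it for every Kraichnan field with $\alpha<1/4$. For these fields the theorem also covers densities in $L^p$, $p>1/(1-\alpha)$, with a finite second moment.

\item \textbf{Planar Coulomb gas.} The choice $M=I$ in Theorem~\ref{th:Delort} gives the repulsive Coulomb flow. Adding an antisymmetric matrix gives the mixed flows which arise for Ginzburg--Landau vortices.

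\item \textbf{Power law kernels.} Theorem~\ref{th:General} applies to $K(z)=M|z|^{\beta-1}z$ for every matrix $M$ and every $\beta\in(-1,0)$, provided that $\alpha<(1+\beta)/2$. In the attractive case the noise prevents all collisions, and Proposition~\ref{prop:Sharp} shows that the conclusion fails for $\alpha>(1+\beta)/2$.

The noise is needed in the repulsive case $M=I$ as well. Without it, particles placed on a coordinate axis remain there. For even $N$, the distance $D$ between the barycentres of the left and right halves satisfies $D'\geq D^\beta$, by Jensen's inequality, while second moments stay bounded. Configurations which converge to $\delta_0$ along two different axes therefore have different limits at positive times. With the noise, \eqref{eq:Dobrushin} shows that both converge to the same solution.
\end{enumerate}

\end{document}
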